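# Minimal transversals in RNC, and hypergraph duality in space log^{3/2} N

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a minimal transversal, or equivalently a maximal independent set, of an arbitrary hypergraph can be found in expected polylogarithmic time with polynomially many processors. This settles the randomized form of a problem posed by Karp and Ramachandran in 1990. We also show that hypergraph duality is decidable in deterministic space O(log^{3/2} N), and in time N^{O(log d)} when all edges have size at most d. The latter algorithm is a first-order guess-and-check procedure without counting. An unconditional lower bound shows that, for constant-depth circuits, its exponent cannot be reduced to o(log d / log log d).

## 1. Introduction

Hypergraphs have vertex set V = {1,…,n} and explicitly listed edges. N is the input size, and logarithms are base 2. A *transversal* meets every edge, and an *independent set* contains no edge. Minimal transversals are the complements of maximal independent sets.

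The problem DUAL asks, for simple hypergraphs 𝒢 and ℋ, whether ℋ is the family tr(𝒢) of minimal transversals of 𝒢. Call the pair *cross-intersecting* if every edge of 𝒢 meets every edge of ℋ. This condition is necessary for duality. A simple cross-intersecting pair fails to be dual exactly when it has a *new transversal*: a transversal of 𝒢 that contains no edge of ℋ [GM, Lemma 2.3].

Gottlob and Malizia [GM] showed that a new transversal can be described by O(log² N) bits and checked in first-order logic with counting. They asked whether counting is necessary, what the exact complexity of DUAL is, and whether a *minimal* new transversal can be computed in space O(log² N). Already for empty ℋ, the last question meets an old obstacle: finding even one minimal transversal without a long sequential computation.

### Finding one minimal transversal

For graphs this problem is in NC [KW, Lu]. Its parallel complexity for hypergraphs was posed as an open problem in [KR]. The best results I know are these:

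- Karp, Upfal and Wigderson [KUW] use O(√n) rounds.
- The problem is in RNC for constant edge size r [BL, Ke] and for linear hypergraphs [ŁS].
- Harris [Ha] obtains time roughly (log n)^{2^r}. For general hypergraphs, building on [BGHS], he obtains deterministic time exp(O(log N / log log N)).

**Theorem 1.** A maximal independent set, and hence a minimal transversal, of any hypergraph with nonempty edges can be found by a zero-error randomized EREW PRAM algorithm in expected time O(log¹² N), with N^{O(1)} processors.

With high probability, the algorithm returns exactly the output of sequential greedy in a uniformly random order. For graphs, such a simulation is due to Blelloch, Fineman and Shun [BFS].

### Deciding duality

Fredman and Khachiyan [FK] solved DUAL in time N^{O(log N / log log N)}. Elbassioni, Gajjala and Ray [EGR] recently obtained time N^{O(√(log N / log log N))}, using polynomial space. They explicitly leave the O(log² N) space bound of [Go, GM] unimproved. For edges of size at most d, the classical time bound is N^{O(d)} [EG].

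A *punctured edge* is an edge with one vertex removed.

**Theorem 2.** Let 𝒢, ℋ be cross-intersecting, with all edges of size at most d, where d ≥ 2. Put k = ⌊log d⌋ + 2. If a new transversal exists, then there is a new transversal T and an index j such that

- T agrees on the vertices below j with a union of at most k punctured edges of ℋ;
- V∖T agrees on the vertices above j with a union of at most k punctured edges of 𝒢.

Consequently, nonduality can be verified by guessing O(log d · log N) bits and evaluating a fixed first-order formula without counting. DUAL is decidable in time N^{O(log d)}, and by constant-depth circuits of that size.

This improves on [EGR] whenever log d = o(√(log N / log log N)). For example, if N ≥ 2^{n^ε} for a fixed ε > 0, the time is N^{O(log log N)}.

**Theorem 3.** DUAL is decidable in deterministic space O(log^{3/2} N). For a cross-intersecting pair, a new transversal, if one exists, can be found in that space. It can also be found in parallel time O(log^{3/2} N) with 2^{O(log^{3/2} N)} processors.

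Kobayashi, Kurita and Wasa [KKW] reduce 3-SAT on ν variables to nonduality in time and size 2^{O(ν^{2/3} log^{1/3} ν)}. Space O(log^{3/2−ε} N) would therefore give a 2^{ν^{1−Ω(ε)}} algorithm for 3-SAT. Thus the exponent 3/2 is optimal under Weak ETH, which survives the recently announced disproofs of ETH [MIT].

Given a new transversal T, apply Theorem 1 to {G∩T : G∈𝒢}. This finds a *minimal* new transversal in expected polylogarithmic parallel time, using 2^{O(log^{3/2} N)} processors overall.

The unconditional superpolynomial lower bounds I know for DUAL concern particular algorithms; see [El]. The next result applies to all constant-depth AND/OR/NOT circuits. Their inputs are incidence matrices, with repeated rows allowed.

**Theorem 4.** For every fixed depth, circuits deciding DUAL require size N^{Ω(√(log N / log log N))} for infinitely many N. On the instances used, this bound equals N^{Ω(log n / log log n)}. Hence every first-order verifier needs Ω(log^{3/2} N / √(log log N)) guessed bits on these sizes.

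Theorem 1 is randomized, so it does not settle deterministic NC or the O(log² N)-space question of [GM]. Theorem 3 improves the space bound but not the worst-case time bound of [EGR].

## 2. Proof of Theorem 1

Give each vertex x an independent uniform time t_x ∈ [0,1]. Ties have probability zero and are ignored. *Greedy* scans the vertices in order of time and accepts a vertex if the accepted set remains independent. Let I_s be the set accepted by time s.

For an independent set J and a disjoint set S, let Gr(J,S) be the subset of S accepted when greedy starts from J and scans only S.

By induction along the order, the output of greedy on an ordered set X is the unique independent Y ⊆ X for which every x ∈ X∖Y has a *blocking edge*: an edge consisting of x and earlier vertices of Y. This gives two facts.

**(G1)** Moving an accepted vertex earlier does not change the output.

**(G2)** If P is disjoint from X and Y∪P is independent, then inserting the vertices of P anywhere in the order gives output Y∪P.

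As in [BFS], we process time in short windows. Our analysis adapts the encoding method of Alweiss, Lovett, Wu and Zhang [ALWZ], and especially the minimal-fragment idea of Park and Pham [PP].

### 2.1 Processing one window

Assume for now that edges have size at most r. Fix 0 < τ < τ+η ≤ 1, and put

I = I_τ,  R = {x : τ < t_x ≤ τ+η}.

Given I, we want Gr(I,R). Each v ∈ R runs its own *exploration*, starting from S₁ = {v}. Step i is as follows.

1. Compute A_i = Gr(I,S_i).
2. Call P a *candidate* if P = e∖(I∪A_i) for some edge e, P ⊆ R∖S_i, and I∪P is independent.
3. If there is no candidate, stop, and accept v exactly when v ∈ A_i.
4. Otherwise choose a smallest candidate P_i, breaking ties by the index of its edge e_i. Put S_{i+1} = S_i∪P_i.

The sets P_i are disjoint. They are nonempty because I∪A_i is independent. Also,

$$\text{every edge contained in } I\cup A_i\cup P_i \text{ contains } P_i. \tag{1}$$

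Indeed, such an edge gives a candidate contained in P_i, which must equal P_i.

**Lemma 5.** When the exploration stops, its answer is correct.

*Proof.* Suppose it stops at step i, and let Y = Gr(I,R). The set

K = I ∪ A_i ∪ (Y∖S_i)

is independent, since an edge inside K would give a candidate contained in Y∖S_i.

We show by induction on time that A_i and Y agree on S_i. Consider x ∈ S_i.

If x ∈ A_i, then I, the earlier vertices of Y, and x all lie in K. Hence x ∈ Y.

If x ∉ A_i, then x is blocked by I and earlier vertices of A_i. These vertices of A_i belong to Y by induction, so x ∉ Y. ∎

The main lemma says that explorations are short. The probability is over all the times, including those that determine I.

**Lemma 6.** Let ℓ ≥ 1 and η ≤ τ/(16ℓ³r³). For each vertex v, the probability that v ∈ R and its exploration finds P₁,…,P_ℓ is at most 2·3^{−ℓ}.

*Proof.* Call this event 𝓑. Put

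δ = 1/(4ℓ²r²),  σ = (1−δ)τ,  λ = δτ/ℓ.

Then λ/η ≥ 4r. We will move the sets P_i into intervals of length λ before τ. This greatly increases probability, although there are few ways to undo it.

*Step 1: the relevant vertices of I usually arrive by time σ.*

The exploration depends only on the data 𝒟 consisting of I, R, and the order on R. On 𝓑, collect for each i ≤ ℓ:

- the edge e_i;
- for each x ∈ S_i∖A_i, the first edge that blocks x in the computation of Gr(I,S_i).

Let W be the set of vertices of I in these edges. It is determined by 𝒟. Since |S_i| ≤ ℓr, we have |W| ≤ rℓ(1+ℓr) ≤ 2ℓ²r².

Fix a value of 𝒟, a vertex x ∈ I, and all times except t_x. By (G1), the values of t_x that produce this 𝒟 form an initial segment of [0,τ]. At most a δ fraction of such a segment lies above σ. Therefore

Pr[t_x > σ | 𝒟] ≤ δ.

A union bound over W gives

$$\Pr[\mathcal B]\le 2\Pr[\mathcal B\text{ and }W\subseteq I_\sigma]. \tag{2}$$

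When W ⊆ I_σ, we also have

$$A_i=\mathrm{Gr}(I_\sigma,S_i)\qquad(1\le i\le\ell). \tag{3}$$

This holds because I_σ∪A_i is independent and every rejected vertex retains its chosen blocking edge.

*Step 2: move the sets P_i earlier.*

For a fixed tuple **P** = (P₁,…,P_ℓ), let E_**P** ⊆ [0,1]^V be the event that the exploration from v finds this tuple in its first ℓ steps and W ⊆ I_σ.

Put s_i = σ+iλ, so that s_ℓ = τ. Define an affine map M_**P** on time vectors as follows. For x ∈ P_i, apply to t_x the increasing affine bijection

(τ, τ+η] → (s_{i−1}, s_i].

Leave all other coordinates unchanged. Writing k_i = |P_i| and k = Σk_i, we get

$$\mathrm{vol}\big(M_{\mathbf P}(E_{\mathbf P})\big)=(\lambda/\eta)^k\Pr[E_{\mathbf P}]\ge(4r)^k\Pr[E_{\mathbf P}]. \tag{4}$$

*Step 3: count the ways to undo the move.*

Fix a vector t′ and the sizes k₁,…,k_ℓ. We claim that at most r^k tuples of these sizes satisfy t′ ∈ M_**P**(E_**P**).

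Suppose t′ = M_**P**(t) with t ∈ E_**P**. The sets I_s and A_i below refer to t. Times at most σ are unchanged, and no time is moved into that range, so t′ determines I_σ.

Suppose P₁,…,P_{i−1} are known. Then S_i is known, and inverting the affine maps recovers its original times. By (3), we can determine A_i.

Now delete P₁,…,P_{i−1} and run greedy with times t′ up to time s_i. It scans exactly the vertices with original times at most s_i, together with P_i. Since I∪P_i is independent, (G2) shows that its output is I_{s_i}∪P_i. We have therefore determined the set

I_{s_i} ∪ P_i ∪ A_i.

This set contains e_i, because e_i∩I ⊆ W ⊆ I_σ. Take the first edge it contains. By (1), that edge contains P_i. There are thus at most r^{k_i} choices for P_i, which proves the claim.

*Step 4: sum.*

All the images lie in the unit cube. By the claim and (4), the events E_**P** with specified sizes k₁,…,k_ℓ have total probability at most 4^{−k}. Summing over the sizes and using (2),

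$$\Pr[\mathcal B]\le 2\Big(\sum_{j\ge1}4^{-j}\Big)^{\ell}=2\cdot3^{-\ell}.\qquad\blacksquare$$

### 2.2 The full algorithm

Now allow arbitrary edge sizes, and put b = ⌈3 log N⌉. We first compute I_{1/2}.

Delete all edges of size greater than b. Except with probability N2^{−b}, no deleted edge has all its times at most 1/2. In that case deletion does not change I_{1/2}. Also, except with probability N2^{−b}, no vertex has time at most 2^{−b}.

Let B be the least power of two that is at least 16b⁶. For 1 ≤ j < b, divide (2^{−j−1}, 2^{−j}] into B equal windows. Process these O(b⁷) windows chronologically, starting with I empty. In each window, run all explorations in parallel for at most b steps.

Apply Lemma 6 to the truncated hypergraph with r = ℓ = b. Except with probability O(b⁷N3^{−b}), all explorations stop. By Lemma 5, they compute I_{1/2}.

Let V′ be the set of vertices with times above 1/2. The rest of greedy is greedy on V′ with edges

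{e∖I_{1/2} : e is an original edge contained in I_{1/2}∪V′}.

Conditional on the first half of the process, the times on V′ are independent and uniform on (1/2,1]. Rescale them and repeat. After b such phases, no vertex remains, except with probability N2^{−b}. The total failure probability is O(b⁸N2^{−b}) = O(1/N).

An independence test takes O(log N) time with polynomially many processors. So does finding a smallest candidate, by examining all edges in parallel. Computing A_i takes at most b² successive independence tests. A window therefore takes O(b⁴) time, and all O(b⁸) windows take O(log¹² N) time.

The algorithm only compares times with each other and with dyadic endpoints having O(b) bits. Thus O(b) random bits per vertex suffice, with an additional failure probability O(1/N).

Finally, check in parallel that the output is independent and maximal, and restart on any failure. This proves Theorem 1. ∎

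## 3. Short descriptions of new transversals

Throughout Sections 3 and 4, the pair 𝒢, ℋ is cross-intersecting. Identify sets with their indicator vectors. A partial assignment is *feasible* if it extends to a new transversal.

We use an idea from [EGR]: give a vertex a preferred value whenever this is feasible, so that each departure is witnessed by an edge. We combine it with the classical greedy domination argument for tournaments.

Suppose a new transversal exists. A *strategy* is a finite procedure that starts with the empty assignment and makes two kinds of moves:

- extend the current assignment while preserving feasibility;
- *query* an unassigned vertex and receive a value for it that preserves feasibility.

Its moves may depend on earlier answers and need not be efficiently computable.

**Lemma 7.** Suppose that in every run of a strategy, each edge contains at most d queried vertices, where d ≥ 1. Put k = ⌊log d⌋+2. Then there are a run, an index j, and sets X, Y such that:

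- X is a union of at most k punctured edges of ℋ;
- Y is a union of at most k punctured edges of 𝒢;
- before the jth query, a queried vertex gets value 1 exactly when it lies in X;
- after the jth query, a queried vertex gets value 0 exactly when it lies in Y.

*Proof.* At first, answer 0 whenever this is feasible, and 1 otherwise. Continue as long as all answers so far agree with some union of at most k punctured edges of ℋ. If this lasts for the whole run, take j larger than the number of queries.

Otherwise, let j be the first query after whose answer no such union exists. Choose X to fit the first j−1 answers. After query j, answer 1 whenever this is feasible, and 0 otherwise.

Let T be a new transversal extending the final assignment. Let A be the set of vertices given value 1 in the first j queries. Let B be the set given value 0 in later queries.

For u ∈ A, the value 0 was infeasible when u was queried. So T∖{u} is not a new transversal, and some G_u ∈ 𝒢 satisfies G_u∩T = {u}. Similarly, for v ∈ B, some H_v ∈ ℋ satisfies H_v∖T = {v}.

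The intersection G_u∩H_v is nonempty and contained in {u,v}. Hence

$$v\in G_u\quad\text{or}\quad u\in H_v\qquad(u\in A,\ v\in B). \tag{5}$$

Start with A′ = A and B′ = B. While both are nonempty, averaging (5) shows that at least one of the following steps is possible.

- Choose u such that G_u∖{u} contains at least half of B′, and remove the covered vertices from B′.
- Choose v such that H_v∖{v} contains at least half of A′, and remove the covered vertices from A′.

At the first step of either kind, the set being halved has size at most 2d. There are therefore at most k steps of each kind.

Suppose A′ becomes empty. The chosen sets H_v∖{v} then cover A and lie inside T. Their union agrees with the first j answers, contradicting the choice of j.

So B′ becomes empty. The union Y of the chosen sets G_u∖{u} covers B and is disjoint from T. It therefore describes all later answers. ∎

**Proof of Theorem 2.** Apply Lemma 7 to the strategy that queries 1,…,n in order.

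To specify T, guess j, the value at j, and at most 2k pairs consisting of an edge and its removed vertex. This takes O(log d · log N) bits. Membership in T is first-order definable from the guessed pairs and the vertex order. The assertions that T meets every edge of 𝒢 and contains no edge of ℋ are then first-order. So are simplicity and cross-intersection.

Enumerating the guesses gives the time bound. Taking their disjunction gives the circuit bound. ∎

## 4. Proof of Theorem 3

Suppose a new transversal exists. Put Q = 2^{⌈√(log N)⌉}. We construct a strategy with O(√(log N)) rounds and at most 12Q³ queries per round.

For a partial assignment, let U be the set of unassigned vertices. An edge of 𝒢 is *live* if it has no vertex assigned 1. An edge of ℋ is *live* if it has no vertex assigned 0. Let g and h count the live edges of 𝒢 and ℋ, and put

Ψ = gh|U|.

For each live pair (G,H), the set G∩H is a nonempty subset of U.

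If the assignment is feasible and Ψ = 0, we can finish. When h = 0, assign 1 to all of U. When g = 0, assign 0 to all of U. When U is empty, nothing remains to do. Each case gives a new transversal.

Otherwise we perform the following two steps, which replace Ψ by at most Ψ/Q.

### Step A: query a sample

Fix a prime P with n < P ≤ 2n. We claim that some set

C = {v ∈ U : (αv+β mod P) < c}

satisfies

$$|C|\le12Q^3,\qquad \sum_{\substack{(G,H)\text{ live}\\G\cap H\cap C=\varnothing}}|G\cap H|\le\Psi/Q^3. \tag{6}$$

If |U| ≤ 3Q³, take c = P. Then C = U and the sum is empty.

Otherwise take c = ⌈3Q³P/|U|⌉ and choose α, β uniformly modulo P. The events v ∈ C are pairwise independent, with common probability

p = c/P ∈ [3Q³/|U|, 4Q³/|U|].

By Chebyshev's inequality, C misses a nonempty Z ⊆ U with probability at most 1/(p|Z|). The sum in (6) therefore has expectation at most gh/p ≤ Ψ/(3Q³). Also E|C| ≤ 4Q³. By Markov's inequality, each condition in (6) fails with probability at most 1/3. This proves the claim.

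Query the vertices of C in increasing order. Let g′, h′, U′ describe the resulting assignment. For v ∈ U′, let g_v and h_v count the live edges containing v in the two hypergraphs. Every pair that is still live has its intersection disjoint from C. Hence

$$\sum_{v\in U'}g_vh_v\le\Psi/Q^3. \tag{7}$$

### Step B: handle the infrequent vertices

This step uses the critical-vertex reduction underlying [GM]. Define

U₀ = {v ∈ U′ : h_v ≤ h′/Q},  U₁ = {v ∈ U′∖U₀ : g_v ≤ g′/Q}.

If assigning 0 on U₀ and 1 on U₁ is feasible, do so. Every remaining vertex has g_v h_v ≥ g′h′/Q². By (7), the new value of Ψ is at most Q²Σg_v h_v ≤ Ψ/Q.

Otherwise, choose a new transversal T that extends the current assignment and disagrees with these proposed values as little as possible. Take a vertex u where it disagrees.

If u ∈ U₀∩T, then T∖{u} is not a new transversal. So G∩T = {u} for some G ∈ 𝒢. Assign 1 to u and 0 to G∖{u}. This agrees with T and is therefore feasible. Every edge of ℋ that remains live meets G, so it contains u. At most h_u ≤ h′/Q such edges remain.

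If u ∈ U₁∖T, choose H ∈ ℋ with H∖T = {u}. Assign 0 to u and 1 to H∖{u}. By the symmetric argument, at most g′/Q edges of 𝒢 remain live.

In both cases, the new value of Ψ is again at most Ψ/Q.

### Encoding and replaying a run

Initially Ψ ≤ N³. There are thus O(√(log N)) rounds and 2^{O(√(log N))} queries in total.

By Lemma 7, the answers in some run are described by O(√(log N)) punctured edges, the round and vertex of query j, and its answer. For each round of this run, also record α, β, c, the case used in Step B, and its vertex and edge if applicable. The whole certificate has O(log^{3/2} N) bits.

Given the input and this certificate, the assignment after a round is computable from the preceding assignment in space O(log N). Only membership tests, counting, and arithmetic on O(log N)-bit integers are required. In particular, replay makes no feasibility tests.

Compose these computations, recomputing each intermediate symbol when it is needed. The recursion has depth O(√(log N)), so it uses space O(log^{3/2} N).

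Enumerate all certificates. For each, test whether filling the remaining vertices entirely with 0 or entirely with 1 gives a new transversal. If one exists, some certificate succeeds. Because the result is checked, no certificate produces a false answer. Simplicity and cross-intersection are testable in logarithmic space.

Each round also takes O(log N) parallel time with polynomially many processors. Trying all certificates simultaneously gives the parallel bound. ∎

## 5. Proof of Theorem 4

We adapt the polynomial-evaluation reduction of [KKW] to a subgraph problem. We then use the planting method of Rossman [Ro] and Li, Razborov and Rossman [LRR], tracking polynomial degree so that the pattern may grow.

Circuit size counts wires. We use two standard results.

**Expanders [Bo].** There is h > 0 such that, for every large even μ, some 3-regular graph on μ vertices has at least h·min(|S|, μ−|S|) edges leaving each vertex set S.

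**Iterated switching lemma [Hå, Be].** Consider a circuit of depth Δ and size S. Independently leave each variable free with probability π ≤ (20D)^{−Δ}, and otherwise give it a uniform random value. Except with probability S2^{−D}, the restricted function has a decision tree of depth at most D.

Let t be large. Take such an expander Γ with μ = 2t² vertices and edge set E of size κ = 3t².

For F ⊆ E, let v(F) be the number of vertices it touches. There is a constant γ > 0 such that

$$v(F)\ge\tfrac23|F|+2\gamma\kappa\quad\text{whenever }\kappa/4\le|F|\le\kappa/2. \tag{8}$$

Indeed, v(F) ≥ μ/4. If v(F) ≤ 3μ/4, expansion gives 3v(F) ≥ 2|F|+hμ/4. Otherwise v(F)−2|F|/3 ≥ μ/4.

Choose a prime q ∈ [κ,2κ]. Let Σ be the set of polynomials of degree less than t over 𝔽_q, and put a = |Σ| = q^t.

Introduce a Boolean variable x_{ij,α,β} for each ij ∈ E with i < j, and α, β ∈ Σ. For y ∈ Σ^μ, put

F_y = {x_{ij,y_i,y_j} : ij ∈ F}.

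Identify an input with its set X of true variables. Define SUB(X) = 1 exactly when E_y ⊆ X for some y.

### 5.1 Reducing SUB to nonduality

Use the variables as hypergraph vertices. Say that x_{ij,α,β} has *type* ij and *assigns* α to i and β to j. Choose distinct z_f ∈ 𝔽_q for f ∈ E.

For f ∈ E and c ∈ 𝔽_q^μ, let G_{f,c} consist of those x ∈ X that have type f or assign to some i a polynomial α with α(z_f) ≠ c_i.

For fixed f, a set T ⊆ X meets every G_{f,c} exactly when one of the following holds:

- T contains a vertex of type f;
- two vertices of T assign to the same i polynomials that differ at z_f.

Either condition clearly suffices. If neither holds, choosing c_i to be the common value assigned to i at z_f gives a missed edge.

Let T be a minimal transversal of all these edges. Suppose two of its vertices assign different polynomials to the same i. These polynomials agree at no more than t−1 points, so this pair handles all but t−1 types. Each remaining type is handled by at most two vertices of T. Minimality gives |T| ≤ 2t.

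If there is no such pair, T contains a vertex of every type, and its assignments are consistent. Hence T contains some E_y. Conversely, every E_y ⊆ X is a minimal transversal of size κ > 2t.

Let 𝒢 consist of the inclusion-minimal sets G_{f,c}. Let ℋ consist of its minimal transversals of size at most 2t. We have shown that

SUB(X) = 1 if and only if ℋ ≠ tr(𝒢).

There are n = κa² = 2^{Θ(t log t)} vertices. Use one matrix row for each (f,c) and one for each set of at most 2t vertices. Then N = 2^{Θ(t² log t)}.

Constant-depth circuits of size N^{O(1)} can test which rows belong to 𝒢 or ℋ. They can overwrite every other row by the first qualifying row of the same matrix. If ℋ is empty, they answer directly: SUB(X) = 1 exactly when no G_{f,c} is empty.

Both √(log N / log log N) and log n / log log n are Θ(t). It therefore suffices to show that constant-depth circuits for SUB have size 2^{Ω(t³ log t)}.

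### 5.2 The lower bound for SUB

Suppose a circuit of fixed depth Δ and size S computes SUB. We may assume S ≤ a^μ, since otherwise the bound holds. Put

p = a^{−2/3−γ},  π = a^{−γ},  D = ⌈2μ log a⌉.

Since D is polynomial in t, we have π ≤ (20D)^{−Δ} for large t.

Choose a restriction in two stages. First set each variable to 0 independently with probability 1−p. Then apply the switching lemma's restriction to the remaining variables. Let X be the set of variables fixed to 1. Independently choose y uniformly from Σ^μ.

Regard each gate as a function on subsets Z ⊆ E_y, evaluated at the input X∪Z.

*With probability 1−o(1), the output is the AND of the κ variables in E_y.* The probability that X meets E_y is at most κp = o(1). If y′ differs from y in j places, then E_{y′}∖E_y has at least 3j/2 variables. Thus the probability that X∪E_y contains another solution is at most

$$\sum_{j\ge1}\binom\mu j a^jp^{3j/2}=(1+a^{-3\gamma/2})^\mu-1=o(1).$$

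Replace each AND or OR gate by a binary tree. This gives at most S gates. Each computes a function that still has a circuit of depth Δ and size at most S.

Consider their real multilinear degrees as functions of Z. Inputs have degree at most 1, and a binary gate has degree at most the sum of its input degrees. When the output has degree κ, some gate therefore has degree between κ/4 and κ/2. That gate has a nonzero monomial F_y with F as in (8).

Now fix a gate g and such a set F. Call a copy F_y *marked* if its coefficient

$$\sum_{Z\subseteq F_y}(-1)^{|F_y\setminus Z|}g(X\cup Z)$$

is nonzero. The set of marked copies depends only on X, and marked copies are disjoint from X. Given X, each marked copy is entirely free with probability at least (pπ)^{|F|}. It is then a nonzero monomial of the restricted function.

A decision tree of depth D has at most (D+1)^{2κ} nonzero monomials of degree at most κ. Indeed, only paths reading at most κ ones contribute. There are at most (D+1)^κ such paths, and each contributes at most (D+1)^κ such monomials.

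There are a^{v(F)} ≤ a^μ copies of F. The switching lemma gives

$$(p\pi)^{|F|}\,\mathbb E[\#\text{ marked copies}]\le(D+1)^{2\kappa}+a^\mu S2^{-D}\le2(D+1)^{2\kappa}.$$

By (8), a^{v(F)}(pπ)^{|F|} ≥ a^{γκ}. So the random copy F_y is marked with probability at most 2(D+1)^{2κ}a^{−γκ}.

A union bound over gates and sets F yields

$$1-o(1)\le S\cdot2^{\kappa+1}(D+1)^{2\kappa}a^{-\gamma\kappa}.$$

Since log D = O(log t) and log a = Θ(t log t), it follows that S ≥ a^{γκ/2} = 2^{Ω(t³ log t)} for large t. This proves the circuit lower bound.

Finally, a first-order verifier with s guessed bits gives constant-depth circuits of size 2^s N^{O(1)}. The bound on guessed bits follows. ∎
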